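\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\operatorname{PR}}
\newcommand{\GR}{\operatorname{GR}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\bj}{\boldsymbol j}

\title{Anticoncentration for polynomials far from low rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
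\maketitle

\begin{abstract}\noindent
Let $f$ be a polynomial of fixed degree $d$ in independent Bernoulli random variables. If $d=1$ and $f$ has $N$ nonzero coefficients, then every point probability is $O(N^{-1/2})$, by the Erd\H os--Littlewood--Offord theorem. For $d\ge2$ this fails, as products of polynomials show. We prove that sums of boundedly many products are essentially the only obstruction. If $f$ takes some value with probability $\rho$, then after discarding $O(\rho^{-\varepsilon})$ variables and changing $O(\rho^{-2-\varepsilon})$ coefficients, the squarefree degree-$d$ terms of $f$ agree with those of a sum of $O(1)$ products of forms of lower degree. The coefficients are arbitrary, and the exponent $2$ is optimal. In particular, an $n$-variable polynomial that is far from having this shape has point probabilities at most $n^{-d/2+\varepsilon}$. We deduce an almost-optimal bound for weighted subgraph counts in random graphs and hypergraphs. The proof rests on an almost lossless decoupling argument and a uniform bound for integer zeros of multilinear systems.
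\end{abstract}

\section{Introduction}

Fix $p\in(0,1)$, and let $\xi=(\xi_1,\dots,\xi_n)$ have independent entries, each equal to $1$ with probability $p$ and to $0$ otherwise. For a polynomial $f$ in $n$ variables, put
\[
\rho(f)=\max_z\Pr(f(\xi)=z).
\]
The Erd\H os--Littlewood--Offord theorem~\cite{Erd} gives $\rho(f)=O(N^{-1/2})$ for a linear form with $N$ nonzero coefficients. The problem for higher degrees came to prominence through work of Costello, Tao and Vu~\cite{CTV} on random symmetric matrices. Meka, Nguyen and Vu~\cite{MNV} showed that $\rho(f)\le M^{-1/2+o(1)}$ if $f$ has fixed degree $d$ and contains $M$ squarefree monomials of degree $d$ on disjoint sets of variables (see \cite{KS2} for the sharp quadratic bound). Since $M\le n$, a bound of this type never goes below $n^{-1/2}$.

Many natural polynomials are far more anticoncentrated than this, and subgraph counts are the standard example. The number $X_H$ of copies of a connected $h$-vertex graph $H$ in $\GG(n,p)$ is a polynomial in $\binom n2$ variables, for which the general bound gives $n^{-1+o(1)}$. Fox, Kwan and Sauermann~\cite{FKS} proved that its point probabilities are at most $n^{1-h+o(1)}$. Sah and Sawhney~\cite{SS} then obtained a local limit theorem, which has been extended to joint counts~\cite{SSZ} and, for cliques, to sparse random graphs~\cite{AM,CHZ}. These arguments all use detailed knowledge of the polynomial at hand. One would like to know which general property of a polynomial lets it beat the square root of the number of variables.

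An optimistic guess is that a polynomial with $N$ monomials behaves like a sum of $N$ independent terms, so that $\rho(f)$ is at most about $N^{-1/2}$. There is an algebraic obstruction. A product vanishes whenever one factor does, so a multiple of $x_1+\dots+x_n-\lfloor pn\rfloor$ has a point probability of order at least $n^{-1/2}$, however many monomials it has. Sums of a few products can be concentrated for the same reason. Recall that a form $g$ of degree $d$ has \emph{strength} (or \emph{Schmidt rank}) at most $r$ if $g=u_1v_1+\dots+u_rv_r$ for some forms $u_i,v_i$ of positive degree. For $d=1$ this means that $g=0$.

The inverse problem asks whether low strength is the only obstruction. Over a fixed finite field, the analogous statement is a theorem of Green and Tao~\cite{GT} and of Kaufman and Lovett~\cite{KL}. In the Littlewood--Offord setting, the linear inverse theory is well developed~\cite{TV,NV}, and most further work concerns degree two. Costello~\cite{Cos} showed that a dense bilinear form with $\rho\ge n^{-1+\varepsilon}$ is close to rank one. Nguyen~\cite{Ngu} described quadratic forms with $\rho\ge n^{-O(1)}$, without sharp exponents. Kwan and Sauermann~\cite{KS1} proved that a quadratic polynomial with coefficients in a fixed finite set and $\rho\ge n^{-1+\varepsilon}$ is close to bounded rank.

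In higher degree, Costello conjectured that a $d$-linear form with $\rho\ge n^{-d/2+\varepsilon}$ is close to a single product. This is false: Jin, Kwan, Sauermann and Wang~\cite{JKSW} (with an appendix joint with Sah and Sawhney) showed that the correct threshold for that conclusion is $n^{-1+\varepsilon}$. They also obtained power improvements on $n^{-1/2}$ for quadratic polynomials with arbitrary coefficients. Grebennikov and Kwan~\cite{GK} treated polynomials built from boundedly many linear forms. To our knowledge, no inverse theorem for general polynomials reaching the exponent $d/2$ was known for any $d\ge3$.

We prove an inverse theorem with the optimal exponent in every degree. It places no restriction on the coefficients and does not involve the number of variables, so it applies equally to dense and sparse polynomials.

\begin{thm}\label{thm:main}
Fix $d\ge1$, $p\in(0,1)$ and $\varepsilon>0$. There are constants $r$ and $C$ such that the following holds. Let $\FF$ be a subfield of $\CC$, let $f\in\FF[x_1,\dots,x_n]$ have degree at most $d$, and write $\rho=\rho(f)$. Then there are a form $g$ of degree $d$ and strength at most $r$ over $\FF$, and a set $S$ of at most $C\rho^{-\varepsilon}$ variables, such that $f$ and $g$ have the same coefficient on all but at most $C\rho^{-2-\varepsilon}$ of the squarefree degree-$d$ monomials that avoid $S$.
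\end{thm}

The sum of $N$ monomials of degree $d$ on disjoint sets of variables shows that the exponent $2$ cannot be lowered. Some exceptional set $S$ is needed too. If $L_1,\dots,L_t$ are sums of many variables, then $x_1L_1+\dots+x_tL_t$ vanishes with probability at least $(1-p)^t$, and it can be far from strength $r$ once $t$ is large in terms of $r$.

For dense polynomials, Theorem~\ref{thm:main} shows that Costello's exponent $d/2$ is correct if a bounded number of products is allowed in place of one.

\begin{cor}\label{cor:dense}
Fix $d\ge2$, $p\in(0,1)$ and $\varepsilon\in(0,1/2)$. There is $r$ such that the following holds for large $n$. If $f\in\CC[x_1,\dots,x_n]$ has degree $d$ and $\rho(f)\ge n^{-d/2+\varepsilon}$, then one can change at most $n^{d-\varepsilon}$ coefficients of $f$ so that its degree-$d$ part has strength at most $r$.
\end{cor}

Here $d/2$ is optimal, as one sees by choosing the coefficients at random from $\{-1,0,1\}$.

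Fox, Kwan and Sauermann~\cite{FKS} asked about anticoncentration in random hypergraphs, and for induced copies. Theorem~\ref{thm:main} gives a bound in both settings, and it allows each copy to carry its own weight. Let $\GG^{(\ell)}(n,p)$ be the binomial random $\ell$-uniform hypergraph.

\begin{cor}\label{cor:subgraphs}
Fix $p\in(0,1)$, $c>0$, $\ell\ge2$ and a connected $\ell$-uniform hypergraph $H$ with $h\ge\ell$ vertices. Give each copy of $H$ in the complete $\ell$-uniform hypergraph on $n$ vertices a complex weight, so that at least $cn^h$ weights are nonzero. Let $X$ be the total weight of the copies present in $\GG^{(\ell)}(n,p)$. Then
\[
\max_z\Pr(X=z)\le n^{-h/2+o(1)}.
\]
The same bound holds for the number of induced copies of any fixed $\ell$-uniform hypergraph on $h$ vertices, connected or not.
\end{cor}

The bound from \cite{MNV} in this setting is $n^{-\ell/2+o(1)}$. For weighted counts the exponent $h/2$ is optimal, since random signs give variance $O(n^h)$. For unweighted counts in graphs, the results of \cite{FKS,SS,SSZ} remain stronger.

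The method also has a consequence in number theory. Birch's theorem~\cite{Bir} counts the integer zeros of a fixed form of high rank. We obtain an upper bound with essentially the same exponent that is independent of the coefficients. Uniform bounds of this kind with exponents close to $n-3$ and $n-4$ are due to Heath-Brown~\cite{HB} and Marmon~\cite{Mar}.

\begin{thm}\label{thm:points}
Fix $d\ge2$ and $\varepsilon>0$. There is $r$ such that if $f\in\CC[x_1,\dots,x_n]$ has degree $d$ and its degree-$d$ part has strength greater than $r$, then for all $B\ge1$ the number of zeros of $f$ in $\ZZ^n\cap[-B,B]^n$ is $O_{n,d,\varepsilon}(B^{n-d+\varepsilon})$.
\end{thm}

\subsection{Basic definitions and notation}

We write $[n]=\{1,\dots,n\}$ and identify variables with their indices. Implied constants may depend on parameters described as fixed, but never on the coefficients of a polynomial or tensor.

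A \emph{$d$-tensor} is a function $T:V_1\times\dots\times V_d\to\CC$, where the $V_i$ are finite sets. We identify it with the $d$-linear form $T(y^1,\dots,y^d)=\sum_aT(a)y^1_{a_1}\cdots y^d_{a_d}$. Its \emph{partition rank} $\PR(T)$ (see \cite{Nas}) is the least number of terms needed to write $T$ as a sum of products $P(a_J)P'(a_{[d]\setminus J})$ with $\emptyset\ne J\subsetneq[d]$. A nonzero $1$-tensor has infinite partition rank. Partition rank is subadditive and does not increase on passing to a subtensor. The \emph{joint rank} of $T_1,\dots,T_m$ is the least partition rank of a nontrivial complex linear combination of them.

For $i\in[d]$, the \emph{geometric rank} $\GR_i(T)$ is the codimension of the variety of those $(y^j)_{j\ne i}$ for which $T(y^1,\dots,y^d)=0$ for all $y^i$. The empty set has infinite codimension. Apart from classical facts, the only outside result we use is the following. The first inequality is elementary~\cite{KMZ}, and the second is due to Cohen and Moshkovitz~\cite{CM}, following related work of Schmidt~\cite{Sch}.

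\begin{fact}\label{fact:rank}
For each $d$ there is $C_d\ge1$ such that $\GR_i(T)\le\PR(T)\le C_d\GR_i(T)$ for every complex $d$-tensor $T$ and every $i\in[d]$.
\end{fact}

In particular, a diagonal tensor with $t$ nonzero entries has partition rank at least $t$.

\section{Discussion and main ideas of the proof}\label{sec:outline}

It is convenient to prove Theorem~\ref{thm:main} in contrapositive form.

\begin{defn}
A polynomial $f$ over $\FF$ of degree at most $d$ is \emph{$(r,N,\eta)$-rigid} if the following holds. For every form $g$ of degree $d$ and strength at most $r$ over $\FF$, and every set $S$ of at most $N^\eta$ variables, at least $N$ squarefree degree-$d$ monomials avoiding $S$ have different coefficients in $f$ and $g$.
\end{defn}

\begin{thm}\label{thm:rigid}
Fix $d\ge1$, $p\in(0,1)$ and $\eta\in(0,1/2)$. There are $r$ and $N_0$ such that if $N\ge N_0$ and $f$ is $(r,N,\eta)$-rigid, then $\rho(f)\le N^{-1/2+\eta}$.
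\end{thm}

To deduce Theorem~\ref{thm:main}, take $\eta=\varepsilon/(4+2\varepsilon)$ and $N=C\rho^{-2-\varepsilon}$ with $C>\max(N_0,1)$. Then $N^{-1/2+\eta}<\rho$, so $f$ is not rigid, and $N^\eta\le C\rho^{-\varepsilon}$. The case $d=1$ of Theorem~\ref{thm:rigid} is the Erd\H os--Littlewood--Offord theorem, so we will assume that $d\ge2$.

The usual approach to such problems is \emph{decoupling}~\cite{CTV}. One splits the variables into $d$ blocks, takes two copies of each block, and forms an alternating sum. This produces one multilinear equation at the price of a $2^d$-th root, which destroys the exponent. We take $k+1$ copies of every block, and obtain $k^d$ multilinear equations at the price of a $(k+1)^d$-th root. If the equations behave independently, each holding with probability about $N^{-1/2}$, then the loss disappears as $k$ grows. (Decoupling with several copies also appears in \cite{JKSW}.) The task is therefore to prove an almost sharp bound for a large system of multilinear equations. This takes three steps.

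First, in Section~\ref{sec:lattice}, we solve a model problem in which there are boundedly many variables, each uniform on a long interval of integers. We use induction on $d$. If the equations have too many solutions in the last block, then the coefficients of that block satisfy many short integer relations. There are few possible lattices of relations, and each one imposes a large system of degree $d-1$. This is in the spirit of Costello's treatment of bilinear forms~\cite{Cos}.

Second, in Section~\ref{sec:weights}, we reduce to the model problem. We replace each variable by a random walk run for some time, which we call its \emph{weight}. The probability that a multilinear system vanishes is convex and nonincreasing in the weights of any one block. So, given any $\nu$ variables of equal weight in a block, we may move all their weight onto one of them, although we cannot choose which. This is a version of the H\"older argument of Hal\'asz~\cite{Hal}, and it is related to the monotonicity of analytic rank~\cite{Lov}.

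Third, we must ensure that the few variables which end up carrying the weight span a tensor of high rank. In Section~\ref{sec:chains} we construct a polynomial $\Phi$ that plays the role of a large determinant. For a rigid polynomial, a subtensor with $\Phi\ne0$ can be built one index tuple at a time, with at least $N$ choices at every step. The reason is that the failure of a step yields a low-rank approximation to $f$. The idea of solving for one entry in a polynomial identity comes from Draisma~\cite{Dra} and from Bik, Draisma and Eggermont~\cite{BDE}. In a sparse polynomial, different steps can distribute weight among the blocks in different ways. To cope with this, we make $\Phi$ vanish to very high order on tensors of low rank.

We combine these steps in Section~\ref{sec:together}, and deduce the applications in Section~\ref{sec:applications}.

\section{Integer zeros of multilinear systems}\label{sec:lattice}

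Let $\Bx_R(B)=\ZZ^R\cap[-B,B]^R$. The goal of this section is the following bound.

\begin{prop}\label{prop:lattice}
Fix integers $d,m\ge1$ and $\varepsilon,\gamma\in(0,1]$. There is $r$ such that the following holds for every fixed $R$. Let $T_1,\dots,T_m$ be $d$-linear forms on $(\CC^R)^d$ with joint rank at least $r$. Let $N\ge2$ and $N^\gamma\le B_1,\dots,B_d\le N$, and let $y^i$ be uniform on $\Bx_R(B_i)$, independently for $i\in[d]$. Then
\[
\Pr\big(T_j(y^1,\dots,y^d)=0\text{ for all }j\in[m]\big)=O\big(N^\varepsilon(B_1\cdots B_d)^{-m}\big).
\]
\end{prop}

\subsection{Preparations}

A lattice $\Lambda\subseteq\ZZ^Q$ is \emph{primitive} if it is the intersection of $\ZZ^Q$ with a subspace. We use three standard facts, in which $Q$, $M$ and $D$ are fixed (see \cite{Cas} for the geometry of numbers).

\begin{itemize}
\item[(F1)] If a lattice $\Lambda\subseteq\ZZ^Q$ of rank $t$ contains $t$ linearly independent vectors from $\Bx_Q(B)$, then $|\Lambda\cap\Bx_Q(B)|=O(B^t/\det\Lambda)$.
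\item[(F2)] For $H\ge1$, there are $O(H^Q(\log2H)^Q)$ primitive lattices in $\ZZ^Q$ with determinant at most $H$. Indeed, the orthogonal lattice has the same determinant, so by Minkowski's second theorem its span has a basis of integer vectors whose lengths have product $O(H)$. Such bases can be counted dyadically.
\item[(F3)] Let $X\subseteq\CC^M$ be a variety of codimension $\kappa$, defined by polynomials of degree at most $D$. A uniformly random point of a finite product set whose sides have at least $t$ elements lies in $X$ with probability $O(t^{-\kappa})$. For sides of size exactly $t$ this follows from B\'ezout's theorem, and in general one averages over subgrids.
\end{itemize}

For a subgroup $\Lambda$ of $\ZZ^R$, let $\dens_B(\Lambda)=|\Lambda\cap\Bx_R(B)|/|\Bx_R(B)|$. The next lemma lets us replace other distributions by the uniform one.

\begin{lem}\label{lem:compare}
Fix $R$ and $A$, and let $B\ge1$. Let $y\in\ZZ^R$ have independent coordinates, each with a unimodal probability mass function bounded by $A/B$. Then $y$ lies in any given coset of a subgroup $\Lambda$ with probability $O(\dens_B(\Lambda))$.
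\end{lem}

\begin{proof}
Tile $\ZZ$ by intervals of $\lfloor B\rfloor+1$ integers, and $\ZZ^R$ by the resulting cubes. Each cube has at most $|\Lambda\cap\Bx_R(B)|$ points of the coset. Consider one coordinate. On all but three of the intervals, the largest mass is at most the average mass on the adjacent interval nearer the mode. So the largest masses on the intervals sum to $O(1/B)$. The largest masses on the cubes therefore sum to $O(B^{-R})$.
\end{proof}

We also need to know that suitable slices of a high-rank system form a much larger high-rank system.

\begin{lem}\label{lem:slice}
Fix $d\ge2$ and $m,Q,r',R\ge1$. Let $T_1,\dots,T_m$ be $d$-linear forms on $(\CC^R)^d$ with joint rank at least $C_d(r'+mQ)$. Then there are $u_1,\dots,u_Q\in\ZZ^R$ with entries $O(1)$ such that the $mQ$ forms $T_j(\cdot,\dots,\cdot,u_a)$ have joint rank at least $r'$.
\end{lem}

\begin{proof}
For $u=(u_1,\dots,u_Q)\in\CC^{RQ}$ and nonzero $c\in\CC^{m\times Q}$, put $T_{c,u}=\sum_{j,a}c_{ja}T_j(\cdot,\dots,\cdot,u_a)$. Call $u$ \emph{bad} if $\GR_1(T_{c,u})<r'$ for some nonzero $c$. By Fact~\ref{fact:rank}, it suffices to find a bounded integer vector $u$ that is not bad.

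Fix $c$, and regard $T_{c,u}$ as a $d$-linear form with last argument $u$. Setting all but one of the $u_a$ to zero shows that this form has partition rank at least $C_d(r'+mQ)$. Hence the variety of $(y^2,\dots,y^{d-1},u)$ at which it vanishes for all $y^1$ has codimension at least $r'+mQ$. The fibre of this variety over $u$ has codimension $\GR_1(T_{c,u})$. So the set of $u$ with $\GR_1(T_{c,u})<r'$ has codimension at least $mQ$. As $c$ ranges over a projective space of dimension $mQ-1$, the bad vectors lie in a proper subvariety. Thus some integer vector is not bad.

It remains to bound its entries. The condition $\GR_1<r'$ is Zariski-closed, because dimension is upper semicontinuous in a family of cones. Projective space is complete, so for each $u$ the set $Z_u$ of systems $(T_1,\dots,T_m)$ for which $u$ is bad is closed. By Noetherianity, the intersection of the $Z_u$ over all integer vectors $u$ equals a finite subintersection. So one of a fixed finite list of vectors always works.
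\end{proof}

\subsection{Proof of Proposition~\ref{prop:lattice}}

We use induction on $d$. If $d=1$ and $r\ge1$, the forms are linearly independent, so all but $m$ suitable coordinates of a solution determine the rest. The probability is then at most $B_1^{-m}$.

Let $d\ge2$. Put $\kappa_0=md/\gamma$, and choose an integer $Q>\kappa_0$ with
\[
\gamma(Q/C_d-m)\ge md\qquad\text{and}\qquad\varepsilon Q\ge md+2+md\kappa_0.
\]
Take $r'\ge Q$ large enough for the proposition to hold in degree $d-1$, for up to $mQ$ forms, with the same $\gamma$ and with $1$ in place of $\varepsilon$. Let $r=\lceil C_d(r'+mQ)\rceil$, and take $u_1,\dots,u_Q$ from Lemma~\ref{lem:slice}.

Write $T=(T_1,\dots,T_m)$, $y'=(y^1,\dots,y^{d-1})$, $B=B_d$ and $B'=B_1\cdots B_{d-1}$. Define $v_a=T(y',u_a)\in\CC^m$, and let $\Lambda'$ be the lattice of $z\in\ZZ^Q$ with $\sum_az_av_a=0$. Let $\Lambda\subseteq\Lambda'$ consist of the integer points in the span of $\Lambda'\cap\Bx_Q(B)$. This lattice is primitive. Let its rank be $Q-\kappa$. All these objects depend only on $y'$.

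\medskip\noindent\emph{Step 1: the last block.} We claim that
\begin{equation}\label{eq:last}
\Pr\big(T(y',y^d)=0\mid y'\big)=O\big(B^{-\kappa}/\det\Lambda\big).
\end{equation}
Let $z$ be uniform on $\Bx_Q(B)$, and independently let $x$ be uniform on $\Bx_R(CB)$, for a large constant $C$. Since the $u_a$ are bounded, $x+\sum_az_au_a$ takes each value in $\Bx_R(B)$ with probability $\Omega(B^{-R})$. So, up to a constant factor, it suffices to bound the probability that $T(y',x)+\sum_az_av_a=0$. Given $x$, this confines $z$ to a coset of $\Lambda'$. By Lemma~\ref{lem:compare} the probability is $O(\dens_B(\Lambda'))$, and $\dens_B(\Lambda')=\dens_B(\Lambda)$. Now (F1) gives \eqref{eq:last}.

\medskip\noindent\emph{Step 2: the $v_a$ span $\CC^m$ with probability $1-O(N^{-md})$.} For nonzero $c\in\CC^m$, consider the $d$-linear form $\sum_jc_jT_j(y',\sum_az_au_a)$ in $(y',z)$. Suppose it is a sum of fewer than $Q$ products. Then some nonzero $z$ annihilates every factor that involves $z$ alone. Substituting this $z$ gives a nontrivial combination of the forms $T_j(\cdot,u_a)$ with partition rank less than $Q\le r'$, a contradiction.

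By Fact~\ref{fact:rank}, the set of complex $y'$ with $c\cdot v_a=0$ for all $a$ therefore has codimension at least $Q/C_d$. Letting $c$ vary, the set where the $v_a$ fail to span has codimension at least $Q/C_d-m$. This set is defined by $m\times m$ minors, so (F3) and the choice of $Q$ give the claim.

\medskip\noindent\emph{Step 3: small lattices are unlikely.} Suppose that the $v_a$ span $\CC^m$, so that $\kappa\ge m$, and that
\begin{equation}\label{eq:small}
B^\kappa\det\Lambda\le N^{-\varepsilon}(BB')^m.
\end{equation}
Then $\det\Lambda\le H:=N^{-\varepsilon}(B')^m$. Also $B^\kappa\le N^{md}$, so $\kappa\le\kappa_0$. By (F2) there are $O(NH^Q)$ possibilities for $\Lambda$.

Fix one of them, together with a basis. If it occurs, then the $m(Q-\kappa)$ forms $T_j(\cdot,\sum_az_au_a)$, with $z$ in the basis, all vanish at $y'$. These forms have joint rank at least $r'$. By induction, they all vanish with probability
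\[
O\big(N(B')^{-m(Q-\kappa)}\big)=O\big(N^{1+md\kappa_0}(B')^{-mQ}\big),
\]
uniformly in $\Lambda$. So the probability that the $v_a$ span and \eqref{eq:small} holds is $O(N^{2+md\kappa_0-\varepsilon Q})=O(N^{-md})$.

Thus \eqref{eq:small} holds with probability $O(N^{-md})=O((BB')^{-m})$. When it fails, \eqref{eq:last} is $O(N^\varepsilon(BB')^{-m})$. This completes the induction.\qed

\section{Test polynomials and chains}\label{sec:chains}

\subsection{A substitute for the determinant}

A \emph{transversal} of $[s]^d$ is a set of $s$ cells, no two of which agree in any coordinate. There are $(s!)^{d-1}$ transversals. A \emph{transversal polynomial} is a linear combination of the monomials $\prod_{a\in\tau}U(a)$, where $\tau$ is a transversal and $U$ is a tensor on $[s]^d$.

\begin{lem}\label{lem:test}
Fix $d\ge2$, an integer $r_0\ge1$ and $\delta\in(0,1)$. For large $s$ there is a nonzero transversal polynomial $\Phi$ on $[s]^d$, with rational coefficients, that has the following property. If $\PR(U_0)\le r_0$ and $\Phi(U_0+U_1)\ne0$, then there is a transversal on which $U_1$ has at least $(1-\delta)s$ nonzero entries.
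\end{lem}

\begin{proof}
Every tensor of partition rank at most $r_0$ is a specialisation of
\[
U_0(a)=\sum_{\emptyset\ne J\subsetneq[d]}\ \sum_{i=1}^{r_0}P_{J,i}(a_J)\,P'_{J,i}(a_{[d]\setminus J}).
\]
There are at most $D=2^{d+1}r_0$ arrays $P_{J,i}$ and $P'_{J,i}$. Treat their entries, and those of $U_1$, as indeterminates, and expand $\Phi(U_0+U_1)$. For some $u$, each monomial has $s-u$ factors from $U_1$ and $2u$ factors from the other arrays. In each coordinate, it uses every index in $[s]$ exactly once. It suffices to choose $\Phi$ so that all monomials with $u>\delta s$ have coefficient zero. Each such monomial imposes one homogeneous rational linear condition on $\Phi$, so we count them.

There are $\binom su^d((s-u)!)^{d-1}$ choices for the factors from $U_1$. List the other $2u$ factors in order. There are at most $D^{2u}$ ways to choose the arrays they come from, and then $(u!)^d$ ways to distribute the remaining indices. Each monomial has $(2u)!\ge(u!)^2$ such listings. So the number of conditions is at most
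\[
\sum_{u>\delta s}\binom su^d((s-u)!)^{d-1}D^{2u}(u!)^{d-2}
=(s!)^{d-1}\sum_{u>\delta s}\binom su\frac{D^{2u}}{u!}
\le(s!)^{d-1}\frac{(2D^2)^s}{\lceil\delta s\rceil!}.
\]
For large $s$ this is less than $(s!)^{d-1}$, the number of unknown coefficients.
\end{proof}

By permuting the indices in each coordinate, we may assume that $\prod_{j=1}^sU(j,\dots,j)$ has a nonzero coefficient in $\Phi$. Put $\Phi_s=\Phi$, and let $\Phi_{j-1}$ be the coefficient of $U(j,\dots,j)$ in $\Phi_j$. Then $\Phi_j$ is a transversal polynomial on $[j]^d$, and $\Phi_0$ is a nonzero constant.

\subsection{Chains in a rigid polynomial}

For the rest of this section and the next, fix $d\ge2$, $p$, $\eta\in(0,1/2)$ and $\Phi$ as above. Let $N$ be large, and put
\[
r=(s!)^{d-1},\qquad\gamma=\frac{\eta}{3d},\qquad K=\lceil N^\gamma\rceil.
\]
Let $f$ be $(r,N,\eta)$-rigid. For $\ba=(a^1,\dots,a^d)\in[n]^d$, let $A(\ba)$ be the coefficient of $x_{a^1}\cdots x_{a^d}$ in $f$ if the $a^i$ are distinct, and zero otherwise.

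\begin{defn}
For $\ba_1,\dots,\ba_j\in[n]^d$, let $A[\ba_1,\dots,\ba_j]$ be the tensor on $[j]^d$ whose $(t_1,\dots,t_d)$-entry is $A(a^1_{t_1},\dots,a^d_{t_d})$. For $0\le j\le s$, the sequence $(\ba_1,\dots,\ba_j)$ is a \emph{chain} if its $dj$ entries are distinct and $\Phi_j(A[\ba_1,\dots,\ba_j])\ne0$. An \emph{extension} of a chain is a tuple that can be appended to give another chain.
\end{defn}

The empty sequence is a chain. The next lemma is the only place where rigidity is used.

\begin{lem}\label{lem:extend}
Every chain of length less than $s$ has a set of $M=\lceil N/(2d)\rceil$ extensions such that each variable lies in at most $\Delta=\lceil N^{1-\eta}\rceil$ of them.
\end{lem}

\begin{proof}
Let the chain be $(\ba_1,\dots,\ba_{j-1})$, and view $\Phi_j(A[\ba_1,\dots,\ba_{j-1},\ba])$ as a function of $\ba$. The terms containing the cell $(j,\dots,j)$ sum to $\phi A(\ba)$, where $\phi=\Phi_{j-1}(A[\ba_1,\dots,\ba_{j-1}])\ne0$. In every other term, the coordinates of $\ba$ are split between at least two factors. Hence
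\[
\Phi_j(A[\ba_1,\dots,\ba_{j-1},\ba])=\phi\cdot\big(A(\ba)-G(\ba)\big),
\]
where $G$ is a sum of at most $r$ products of $\FF$-valued functions of complementary nonempty sets of coordinates. The form $g=\frac1{d!}\sum_{\ba}G(\ba)x_{a^1}\cdots x_{a^d}$ has strength at most $r$ over $\FF$. If a squarefree degree-$d$ monomial has different coefficients in $f$ and $g$, then $A(\ba)\ne G(\ba)$ for some ordering $\ba$ of its variables. So, if $S$ contains the variables of the chain and $|S|\le N^\eta$, then at least $N$ extensions avoid $S$.

Now choose extensions greedily. While fewer than $N/(2d)$ have been chosen, fewer than $N^\eta/2$ variables lie in $\Delta$ of them. Let $S$ consist of these variables and the variables of the chain. Some extension avoiding $S$ has not yet been chosen, and we add it.
\end{proof}

For decoupling, we must split the variables into $d$ blocks without losing the chains. We also split each block into $K$ pieces. This will later guarantee that all the weights are large.

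\begin{lem}\label{lem:partition}
There is a partition of $[n]$ into sets $V_{i,c}$, for $i\in[d]$ and $c\in[K]$, with the following property. For each $\bc\in[K]^d$ there is a family of chains, called \emph{$\bc$-good}, such that:
\begin{itemize}
\item the empty chain is $\bc$-good;
\item every $\bc$-good chain of length less than $s$ has $\Omega(N/K^d)$ extensions that lie in $V_{1,c_1}\times\dots\times V_{d,c_d}$ and yield $\bc$-good chains.
\end{itemize}
\end{lem}

\begin{proof}
For each chain of length less than $s$, fix a set of $M$ extensions as in Lemma~\ref{lem:extend}. Place each variable in one of the $dK$ sets, uniformly and independently. Fix $\bc$, and say that a tuple \emph{fits} if it lies in $V_{1,c_1}\times\dots\times V_{d,c_d}$. Each extension fits with probability $\pi=(dK)^{-d}$.

Declare every chain of length $s$ to be $\bc$-good. Declare a shorter chain to be $\bc$-good if at least $\pi M/4$ of its $M$ fixed extensions fit and yield $\bc$-good chains. Whether a chain is $\bc$-good depends only on the placement of the variables outside it. Let $\beta_j$ be the maximum probability that a chain of length $j$ is not $\bc$-good, so that $\beta_s=0$.

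Consider a chain of length $j<s$. The number of its fixed extensions that fit has mean $\pi M$ and variance at most $\pi Md\Delta$. By Chebyshev's inequality, it is less than $\pi M/2$ with probability $O(K^dN^{-\eta})$. The expected number that fit but do not yield a $\bc$-good chain is at most $\pi M\beta_{j+1}$. By Markov's inequality,
\[
\beta_j\le4\beta_{j+1}+O(K^dN^{-\eta}).
\]
So $\beta_0=O(K^dN^{-\eta})$. Since $K^{2d}N^{-\eta}=o(1)$, a union bound over $\bc$ finishes the proof.
\end{proof}

\section{Decoupling and moving weights}\label{sec:weights}

We start with the decoupling inequality.

\begin{lem}\label{lem:decouple}
Let $\mathcal E(X^1,\dots,X^d)$ be an event determined by independent random objects $X^1,\dots,X^d$. For each $i$, let $X^i_0,\dots,X^i_k$ be copies of $X^i$, all independent. Then
\[
\Pr(\mathcal E)^{(k+1)^d}\le\Pr\big(\mathcal E(X^1_{j_1},\dots,X^d_{j_d})\text{ holds for all }\bj\in\{0,\dots,k\}^d\big).
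\]
\end{lem}

\begin{proof}
The probability that $\mathcal E$ holds for all $k+1$ copies of $X^1$ is $\E\big[\Pr(\mathcal E\mid X^2,\dots,X^d)^{k+1}\big]\ge\Pr(\mathcal E)^{k+1}$. Apply the same argument to this new event and $X^2$, and so on.
\end{proof}

Fix $k\ge1$ and a partition as in Lemma~\ref{lem:partition}. Let $V_i=\bigcup_cV_{i,c}$, and let $T$ be the restriction of $A$ to $V_1\times\dots\times V_d$.

\begin{defn}
Consider a \emph{weight vector} $w\in[0,\infty)^n$. For $i\in[d]$ and $j\in[k]$, let $Y^i_j\in\ZZ^{V_i}$ be a random vector whose $a$-entry is the difference of two independent Poisson variables with mean $w_a/2$. All entries of all these vectors are independent. Define
\[
\Psi(w)=\Pr\big(T(Y^1_{j_1},\dots,Y^d_{j_d})=0\text{ for all }\bj\in[k]^d\big).
\]
\end{defn}

An entry of weight $w_a$ has characteristic function $\exp(-w_a(1-\cos\theta))$. By Fourier inversion, its mass function is $O(w_a^{-1/2})$. This mass function is a convolution of log-concave sequences, so it is unimodal.

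\begin{lem}\label{lem:psi}
The function $\Psi$ is nonincreasing in each coordinate. For each $i$, it is convex as a function of $(w_a)_{a\in V_i}$. Moreover, writing $w_0=p(1-p)$, we have $\rho(f)^{(k+1)^d}\le\Psi(w_0\one)$.
\end{lem}

\begin{proof}
Condition on all the vectors outside block $i$. The event defining $\Psi$ then reads $\sum_{j\in[k],a\in V_i}Y^i_{j,a}v_{j,a}=0$, for some fixed $v_{j,a}\in\CC^{k^d}$. These vectors generate a free abelian group, which we identify with some $\ZZ^q$. With $\theta$ uniform on $[0,2\pi)^q$, the conditional probability equals
\begin{equation}\label{eq:fourier}
\E_\theta\exp\Big(-\sum_{a\in V_i}w_a\sum_{j\in[k]}\big(1-\cos(\theta\cdot v_{j,a})\big)\Big).
\end{equation}
This is convex and nonincreasing in $(w_a)_{a\in V_i}$, which proves the first two assertions.

For the last one, apply Lemma~\ref{lem:decouple} to the event $f(\xi)=z$, with $X^i$ the restriction of $\xi$ to $V_i$. For $\bj\in[k]^d$, take the alternating sum of the values of $f$ at the $2^d$ points whose $i$-th block is $X^i_0$ or $X^i_{j_i}$. Every monomial that misses some $V_i$ cancels. Since $f$ has degree at most $d$, we obtain
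\[
\rho(f)^{(k+1)^d}\le\Pr\big(T(X^1_{j_1}-X^1_0,\dots,X^d_{j_d}-X^d_0)=0\text{ for all }\bj\in[k]^d\big).
\]
Now replace the differences by the vectors $Y^i_j$ with all weights $w_0$, one block at a time. To treat block $i$, condition on the other blocks and on $X^i_0$. The event then says that $\sum_{j,a}X^i_{j,a}v_{j,a}$ takes a certain value. We have
\[
|\E e^{\mathrm i t\xi_1}|^2=1-2w_0(1-\cos t)\le e^{-2w_0(1-\cos t)}.
\]
So, by Fourier inversion, the conditional probability is at most \eqref{eq:fourier} with all weights equal to $w_0$. Hence no replacement decreases the probability.
\end{proof}

We now move all the weight onto a single chain.

\begin{lem}\label{lem:move}
There are a chain $(\ba_1,\dots,\ba_s)$ with all $a^i_t\in V_i$, and a weight vector $w$ supported on its entries, such that $\Psi(w_0\one)\le\Psi(w)$ and
\[
N^{2\gamma/3}\le w_{a^i_t}\le N^2\quad\text{for all }i,t,\qquad\quad\prod_{i=1}^dw_{a^i_t}\ge N^{1-o(1)}\quad\text{for all }t.
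\]
\end{lem}

\begin{proof}
The vector $w_0\one_{V_i}$ is the average of the vectors $Kw_0\one_{V_{i,c}}$ over $c\in[K]$. By convexity, we can replace it by one of them without decreasing $\Psi$. Do this for each $i$. We obtain $\bc\in[K]^d$ such that each variable in $W_i:=V_{i,c_i}$ has weight $sb$, where $b=Kw_0/s$, and all other weights are zero.

We now build a $\bc$-good chain in $s$ rounds, starting from the empty chain. In each round we spend weight $b$ from every variable in $W_1\cup\dots\cup W_d$. At the start of a round, take a set $E$ of extensions as in Lemma~\ref{lem:partition}, with $\Omega(N/K^d)\le|E|\le N$. Put $L=1+\log N$. For $i=1,\dots,d$ in turn, do the following.

Sort the variables by the number of tuples in $E$ that have them as $i$-th coordinate. Since $\sum_{\nu\le N}1/\nu\le L$, there is an integer $1\le\nu_i\le N$ such that $\nu_i$ of the variables each occur in at least $|E|/(\nu_iL)$ tuples. The average of $b\nu_i\one_{\{a\}}$ over these $\nu_i$ variables $a$ is at most $b\one_{W_i}$ in every coordinate. By monotonicity and convexity, for one of these variables we can subtract $b\one_{W_i}$ from the weight vector and add $b\nu_i\one_{\{a\}}$ without decreasing $\Psi$. Make this change, and keep in $E$ only the tuples whose $i$-th coordinate is $a$.

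After these $d$ steps, exactly one tuple remains, and we append it to the chain. Comparing with the initial size of $E$ gives $\nu_1\cdots\nu_d=\Omega(N/(K^dL^d))$. The weights added to the entries of this tuple lie between $b$ and $bN$, and their product is $b^d\nu_1\cdots\nu_d=\Omega(N/L^d)$. After $s$ rounds, only the added weights are left. As $b=\Theta(N^\gamma)$, the lemma follows.
\end{proof}

\section{Putting everything together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We may assume that $d\ge2$. Let $\gamma=\eta/(3d)$. Choose $k$ large and $\delta\in(0,1/(5d))$ small, so that
\begin{equation}\label{eq:k}
\frac{(1-5d\delta)k^d/2-1}{(k+1)^d}>\frac12-\eta.
\end{equation}
Let $r_1\ge1$ be the rank given by Proposition~\ref{prop:lattice} for $k^d$ forms of degree $d$, with $1$ and $\gamma/3$ in place of $\varepsilon$ and $\gamma$. Apply Lemma~\ref{lem:test} with $r_0=\lceil r_1(3/\delta)^d\rceil$ and $\delta$, to obtain $s$ and $\Phi$. Let $r=(s!)^{d-1}$.

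Let $f$ be $(r,N,\eta)$-rigid, with $N$ large. Take a chain and a weight vector $w$ from Lemma~\ref{lem:move}. Put $U=A[\ba_1,\dots,\ba_s]$, so that $\Phi(U)\ne0$. Write $w_{a^i_t}=N^{\lambda^i_t}$. Then $0\le\lambda^i_t\le2$, and
\begin{equation}\label{eq:total}
\sum_{i,t}\lambda^i_t\ge(1-\delta)s.
\end{equation}

In each coordinate $i$, divide the indices $t\in[s]$ into classes according to the value of $\lfloor\lambda^i_t/\delta\rfloor$. This cuts $[s]^d$ into at most $(3/\delta)^d$ product sets. Call such a set \emph{heavy} if its $d$ values $u_1,\dots,u_d$ satisfy $(u_1+\dots+u_d)\delta\ge1-5d\delta$. We claim that the restriction of $U$ to some heavy set has partition rank at least $r_1$.

Suppose not. Let $U_0$ agree with $U$ on the heavy sets and vanish elsewhere. Then $\PR(U_0)\le r_0$. By Lemma~\ref{lem:test}, applied with $U_1=U-U_0$, some transversal has at least $(1-\delta)s$ cells outside the heavy sets. For such a cell $(t_1,\dots,t_d)$ we have $\sum_i\lambda^i_{t_i}\le1-4d\delta$, and for every cell this sum is at most $2d$. A transversal uses every index in every coordinate exactly once, so
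\[
\sum_{i,t}\lambda^i_t\le(1-4d\delta)s+2d\delta s<(1-\delta)s.
\]
This contradicts \eqref{eq:total}, and proves the claim.

Let $U'$ be the restriction of $U$ to a heavy set, with $\PR(U')\ge r_1$. Let $B_i^2$ be the least weight of a variable in the $i$-th side of this set. Then $N^{\gamma/3}\le B_i\le N$ and $B_1\cdots B_d\ge N^{(1-5d\delta)/2}$. Lower the weights in the $i$-th side to $B_i^2$, and lower all remaining weights to zero. This does not decrease $\Psi$.

The resulting value of $\Psi$ is the probability that the $k^d$ forms $U'(Y^1_{j_1},\dots,Y^d_{j_d})$ all vanish. Regard them as $d$-linear forms in the concatenated vectors $(Y^i_1,\dots,Y^i_k)$, padded with dummy coordinates to have length $R=ks$. Any nontrivial combination of them has a nonzero multiple of $U'$ as a subtensor, so their joint rank is at least $r_1$.

Given the other blocks, the solutions in block $i$ form a subgroup of $\ZZ^R$. By Lemma~\ref{lem:compare}, we may therefore replace the blocks one at a time by uniform vectors on $\Bx_R(B_i)$, losing only a constant factor. Lemmas~\ref{lem:psi} and~\ref{lem:move} and Proposition~\ref{prop:lattice} now give
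\[
\rho(f)^{(k+1)^d}=O\big(N(B_1\cdots B_d)^{-k^d}\big)=O\big(N^{1-(1-5d\delta)k^d/2}\big).
\]
By \eqref{eq:k}, we have $\rho(f)\le N^{-1/2+\eta}$ for large $N$.
\end{proof}

\section{Proofs of the applications}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Apply Theorem~\ref{thm:main} with $\varepsilon/d$ in place of $\varepsilon$. We have $|S|=O(n^{\varepsilon/2})$, and $O(n^{d-3\varepsilon/2})$ squarefree monomials avoiding $S$ need to be changed. There are $O(n^{d-1+\varepsilon/2})$ monomials of degree $d$ that meet $S$ or are not squarefree. Both quantities are $o(n^{d-\varepsilon})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subgraphs}]
Let $H$ have vertex set $[h]$ and $d$ edges. If $d=1$, the claim is the Erd\H os--Littlewood--Offord theorem, so suppose that $d\ge2$. Let $f$ be any polynomial of degree $d$ in the edge indicators whose degree-$d$ part is the weighted count $X$. Fix $r$ and $\eta<1/h$. By Theorem~\ref{thm:rigid}, it suffices to show that $f$ is $(r,\alpha n^h,\eta)$-rigid for some constant $\alpha>0$ and all large $n$.

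For a partition $[n]=Z_1\cup\dots\cup Z_h$, each element of $Z_1\times\dots\times Z_h$ defines a copy of $H$. By averaging, we can choose the partition so that at least $c'n^h$ elements give copies of nonzero weight, where $c'=ch^{-h}$. In particular, each $|Z_i|$ is at least $c'n$. For an edge $e$ of $H$, let $V_e$ be the set of variables corresponding to $\ell$-sets with one vertex in $Z_i$ for each $i\in e$. These $d$ sets are disjoint.

Suppose that $g$ has strength at most $r$, that $|S|\le(\alpha n^h)^\eta$, and that $f$ and $g$ differ on fewer than $\alpha n^h$ squarefree degree-$d$ monomials avoiding $S$. Let $T_f$ and $T_g$ be the coefficient tensors of $f$ and $g$ on $\prod_eV_e$. Expanding each product in $g$ shows that $\PR(T_g)\le2^dr$.

Put $t=2^dr+1$, and choose $t$ independent uniform elements of $Z_1\times\dots\times Z_h$. With probability at least $(c')^t-o(1)$, the resulting copies of $H$ have nonzero weights, are vertex-disjoint, and use no variable in $S$. Any given cell of $\prod_eV_e$ covers a vertex of each $Z_i$. So all its edges belong to the chosen copies with probability at most $\prod_i(t/|Z_i|)\le t^h/(c'n^h)$. If $\alpha$ is small, there is therefore an outcome with the above properties in which $T_f$ and $T_g$ agree on the $t\times\dots\times t$ subtensor spanned by the chosen edges.

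As $H$ is connected, every copy of $H$ among these edges is one of the $t$ chosen copies. So this subtensor of $T_f$ is diagonal with $t$ nonzero entries. This contradicts $\PR(T_g)<t$.

Finally, the number of induced copies of an $h$-vertex hypergraph is a polynomial of degree $\binom h\ell$. Its top-degree part is a nonzero multiple of the number of copies of the complete $\ell$-uniform hypergraph on $h$ vertices, so the above argument applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
We may assume that $B\ge2$. Let $X^1$ be uniform on $\Bx_n(dB)$, and let $X^2,\dots,X^d$ be uniform on $\Bx_n(B)$, all independent. Their sum takes each value in $\Bx_n(B)$ with probability $\Omega(B^{-n})$. So it suffices to bound $q=\Pr(f(X^1+\dots+X^d)=0)$ by $O(B^{-d+\varepsilon})$.

Let $T$ be the symmetric $d$-linear form for which $T(x,\dots,x)/d!$ is the degree-$d$ part of $f$. Then $\PR(T)>r$. Lemma~\ref{lem:decouple} and alternating sums show that $q^{(k+1)^d}$ is at most the probability that $T(X^1_{j_1}-X^1_0,\dots,X^d_{j_d}-X^d_0)=0$ for all $\bj\in[k]^d$. By Lemma~\ref{lem:compare}, we may replace these differences by independent uniform vectors on $\Bx_n(B)$, one block at a time, losing a constant factor. If $r$ is large in terms of $d$ and $k$, then Proposition~\ref{prop:lattice} with $N=B$ gives $q^{(k+1)^d}=O(B^{1-dk^d})$. Taking $k$ large in terms of $d$ and $\varepsilon$ completes the proof.
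\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} identifies the top-degree structure of every bounded-degree polynomial that is noticeably more concentrated than the number of its monomials suggests. Our bound on $r$ is very large. It would be interesting to find the true dependence of $r$ on $d$ and $\varepsilon$, and to decide whether $\rho^{-\varepsilon}$ can be replaced by a power of $\log(1/\rho)$ when $r$ is large in terms of $d$.

The theorem does not say which polynomials of low strength really are concentrated. In particular, it does not settle the conjecture, discussed in \cite{JKSW,GK}, that $\rho(f)\ge n^{-1+\varepsilon}$ forces $f$ to be close to a single product. That question involves counting integer points on varieties of small dimension, where decoupling is no longer lossless.

Finally, the theorem uses only the monomials of top degree. For an unweighted subgraph count, terms of several degrees each contribute to the anticoncentration, and this is what produces the exponent $h-1$ in \cite{FKS}. A version of Theorem~\ref{thm:main} for systems of polynomials of different degrees might recover that exponent, and give the expected exponent $h-\ell/2$ for connected $\ell$-uniform hypergraphs.

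\end{document}
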